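\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\can}{\operatorname{can}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cut}{\mathsf{Cut}}
\newcommand{\Mul}{\mathsf{Mul}}

\begin{document}

\title[The word problem in free Burnside groups]{Almost linear worst-case and linear average-case complexity\\ of the word problem in free Burnside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The word problem in a free Burnside group of large odd exponent $d$ has been known to be solvable since 1968, and it is known to be in the class {\bf NP}. We show that it is in {\bf P}. In fact, it is solvable in time $O(n^{1+c/\log d})$, where $n$ is the length of an input word and $c$ is an absolute constant. We also show that its average-case complexity is linear if $d$ is large enough. Both statements hold for the identity problem in the Burnside variety, too. This solves a problem of Olshanskii and Shpilrain. The algorithms use a system of canonical forms in which a product is computed by a bounded number of operations of the preceding rank.
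\end{abstract}

\maketitle

\section{Introduction}

The free Burnside group $B(m,d)$ is the quotient of the free group of rank $m$ by the subgroup generated by all $d$th powers. Novikov and Adian proved that for $m\ge2$ and large odd $d$ this group is infinite and has solvable word problem, see \cite{NA}, \cite{Adian}. Much less is known about the cost of a solution. The isoperimetric estimates of \cite[28.2]{Olshanskii} put the problem in {\bf NP}, as recorded in \cite{OS}. To the best of our knowledge, no polynomial-time algorithm was known.

Average-case complexity of the word problem was first studied in \cite{KMSS}. Let $W_n$ be the set of all group words of length $n$ in a finite alphabet, and let $T(w)$ be the runtime of an algorithm (for a multitape Turing machine) on input $w$. The average-case complexity of this algorithm is the function
\[
\frac1{|W_n|}\sum_{w\in W_n}T(w).
\]
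Olshanskii and Shpilrain \cite{OS} found algorithms with linear average-case complexity for several classes of groups, and groups of matrices over the rationals were added in \cite{BJNW}. The usual method is to evaluate the input in a quotient where computation is fast. Burnside groups offer no obvious quotient of this kind. In particular, all their residually finite quotients are finite \cite{Zelmanov}.

Problem 5 of \cite{OS} asks whether, for large odd $d$, the average-case complexity is nevertheless linear for (a) the word problem in $B(m,d)$ and (b) the identity problem in the variety $\mathcal B_d$ of groups of exponent $d$. We answer both questions in the affirmative, and we obtain a nearly linear bound in the worst case as well. Our results are the following.

\begin{itemize}
\item[1.] For every odd $d>10^8$, the worst-case time complexity of the word problem in $B(m,d)$ is $O(n^{1+c/\log d})$, where $c$ is an absolute constant. A normal form of the input can be computed within the same time. See Section \ref{worst}.
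\medskip
\item[2.] For every sufficiently large odd $d$ and every $m$, the average-case time complexity of the word problem in $B(m,d)$ is linear. See Section \ref{average}. The exponent needed here is much larger than $10^8$, and we do not estimate it.
\medskip
\item[3.] The same two bounds hold for the identity problem in $\mathcal B_d$. See Section \ref{identity}.
\end{itemize}

\subsection{The method and earlier work}

A nonempty reduced word that is trivial in $B(m,d)$ contains almost half of a relator $u^d$, see \cite{Coulon}. This does not yield a Dehn algorithm, since passing to the other half may lengthen the word. Moreover, a long relator can be disguised by applying shorter relators in different ways in its different periods. Relators can be nested to depth about $\log n/\log d$, so a polynomial loss at each depth would already be too much. Almost linear algorithms are known for some lacunary hyperbolic groups \cite{Darbinyan}, but there the relators are chosen to be sparse.

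We work in the framework of Atkarskaya, Rips and Tent \cite{ART}. From that paper we take the rank defined by nesting depth, the operation of turning a relator, and the idea of using a cube-free sequence of thresholds to stop information from travelling along a periodic word. Properties (A)--(D) in Theorem \ref{forms} are versions of their induction hypotheses 10--13.

We choose the representatives differently. Each relator along a word receives an integer \emph{angle}. Angles are exactly additive, and turning one relator halfway does not change the angles of the other long relators. The model for the latter property is the strong projection axiom of Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS}; see \cite{CM} for the use of projections in taking quotients. As a result, a multiplication needs at most seven turns in the top rank. Combined with the length estimates of Section \ref{lengths}, this makes the loss per rank an absolute constant.

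Since our representatives are new, we prove all their properties and use no earlier theory of Burnside groups. Thus Sections \ref{canonical} and \ref{lengths} also contain a short proof of the Novikov--Adian theorem, although for exponents far above the known bounds.

\section{Canonical forms}\label{canonical}

Fix an odd $d>10^8$ and put
\[
t=\lfloor d/1000\rfloor,\qquad \tau=2000 .
\]
Let $F$ be the free group on a finite ordered alphabet.

A \emph{period} is a nonempty cyclically reduced word $u$ that is not a proper power. Subwords of positive powers of $u$ are \emph{$u$-periodic}. By the theorem of Fine and Wilf \cite{FW}, if a word of length $|u|+|v|$ is both $u$-periodic and $v$-periodic, then the periods $u$ and $v$ are cyclic shifts of each other.

The \emph{rank} of a period $u$ is one more than the largest rank of a shorter period $v$ such that $v^t$ is $u$-periodic. It is 1 if there is no such $v$. If $v^t$ is $u$-periodic and $v$ is not a cyclic shift of $u$, then $(t-1)|v|<|u|$, so $v$ has smaller rank than $u$. By induction, such periods $v$ exist in every rank smaller than that of $u$.

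A \emph{run} in a reduced word is a maximal occurrence $R$ of a $u$-periodic subword whose \emph{measure} $\|R\|=|R|/|u|$ is at least $2\tau$. Its rank is the rank of $u$. By the previous paragraph, two different runs of the same rank overlap in fewer than $t$ periods of either one.

A \emph{$k$-marker} is a word $u^\tau$, where $u$ is a period of rank greater than $k$. We apply the same terms to paths in Cayley graphs as to their labels.

We are going to construct quotients $G_k$ of $F$ and sets $\mathcal C_k$ of reduced words, with exactly one word $\can_k(g)\in\mathcal C_k$ for each $g\in G_k$. The \emph{canonical path} $[x,y]$ in the Cayley graph of $G_k$ is the path from $x$ labelled $\can_k(x^{-1}y)$. A period $u$ is \emph{$k$-admissible} if its rank is greater than $k$ and $u^{\tau+1}$ occurs in a word from $\mathcal C_k$.

\begin{theorem}\label{forms}
There are epimorphisms $F=G_0\to G_1\to\cdots$, with kernels generated by $d$th powers, and sets of representatives $\mathcal C_0\supseteq\mathcal C_1\supseteq\cdots$, closed under inversion and containing the empty word, with the following properties for every $k$. Here ``marker'' means $k$-marker.
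\begin{itemize}
\item[(A)] If $M$ is a marker and $aMb,\ a'Mb'\in\mathcal C_k$, then $aMb'\in\mathcal C_k$.
\item[(B)] If $X,Y\in\mathcal C_k$, then $\can_k(XY)=X_0\delta Y_0$, where $X_0$ is a prefix of $X$, $Y_0$ is a suffix of $Y$, and $\delta$ is marker-free.
\item[(C)] Let $\gamma$ be a subpath of a canonical path, going from $p$ to $q$. One can remove marker-free initial and terminal segments from $\gamma$ and from $[p,q]$ so that the remaining subpaths coincide or are both empty.
\item[(D)] If $g\in G_k$ and $g^d\ne1$, then $g$ is conjugate to a power of a $k$-admissible period.
\end{itemize}
\end{theorem}

For $k=0$ we take all reduced words, and (A)--(D) are clear. For the rest of this section we assume that $G_k$ and $\mathcal C_k$ have been constructed. Paths lie in the Cayley graph of $G_k$, and runs have rank $k+1$.

Call a word \emph{small} if it is a product of two marker-free words. The letter $U$ will denote a period of rank greater than $k+1$. Any two periods of $U$ contain a marker, so a small word contains fewer than four consecutive periods of $U$. Any three periods of $U$ contain some $v^t$ with $v$ of rank $k+1$. A run containing them would have period $v$, which the theorem of Fine and Wilf forbids. So a run contains fewer than three consecutive periods of $U$.

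Call a word \emph{thin} if it has no subword of the form $U^{40}$. Small words and runs are thin. A product of at most 50 thin words contains no $(k+1)$-marker.

\subsection{Lines and projections}

\begin{lemma}\label{basic}
Suppose two canonical paths start at the same vertex. If they pass through the same marker, then they coincide up to its end. They cannot traverse the same marker in opposite directions.
\end{lemma}

\begin{proof}
In the first case the labels are $aMb$ and $a'Mb'$ with $a=a'$ in $G_k$. Then $aMb'$ and $a'Mb'$ are canonical words for the same element, so they coincide. In the second case the labels would be $aMb$ and $a'M^{-1}b'$ with $aM=a'$ in $G_k$. Then $aM(a')^{-1}$ would be a nonempty canonical word equal to 1.
\end{proof}

If $au^{\tau+1}b\in\mathcal C_k$ with $u$ admissible, then $au^ib\in\mathcal C_k$ for all $i\ge\tau$ by (A). Hence $u$ has infinite order in $G_k$, and all cyclic shifts of $u^{\pm1}$ are admissible.

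Among the cyclic shifts of a period and of its inverse we choose one \emph{standard} period. Any choice will do until Section \ref{lengths}. A \emph{line} $\ell$ is a bi-infinite path labelled $\cdots uuu\cdots$, where $u$ is an admissible standard period of rank $k+1$. Its \emph{base points} are the vertices $\ell(i)=\ell(0)u^i$, $i\in\mathbb Z$. The other vertices get fractional coordinates, and coordinates are defined up to an integer shift.

Every segment of a line lies in a canonical path. Every run of a canonical path goes \emph{along} exactly one line, in a well-defined position and direction. This is because $u$ has infinite order and is not a cyclic shift of $u^{-1}$.

\begin{lemma}\label{projection}
For a line $\ell$ and a vertex $x$ there are coordinates $p^+(x)$ and $p^-(x)$ on $\ell$, differing by at most $\tau+1$, with the following properties.

\noindent{\bf (a)} There is a ray from $x$ that ends with a run along $\ell$ from $p^+(x)$ to $+\infty$. Its initial segments extend to canonical paths starting at $x$, and every canonical path from $x$ with a positive run along $\ell$ follows this ray up to the end of that run. The same holds for $p^-(x)$ and the negative direction.

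\noindent{\bf (b)} The path $[x,y]$ has at most one run along $\ell$. It has a positive one if and only if $p^-(y)-p^+(x)\ge2\tau$, and then this run goes from $p^+(x)$ to $p^-(y)$.
\end{lemma}

\begin{proof}
Suppose a canonical path from $x$ traverses $\tau$ periods of $\ell$ positively. By (A) it can be redirected to follow $\ell$ as far as we like. By Lemma \ref{basic}, all such paths give the same ray. This defines $p^+(x)$, and we put $p^+(x)=+\infty$ if there is no such path. Define $p^-(x)$ symmetrically. Lemma \ref{basic} gives $p^-(x)<p^+(x)+\tau$.

Let a canonical path $[e,f]$ contain the segment $[c,c+3\tau]$ of $\ell$. By (B), either the first third of this segment lies in $[e,x]$, or its last third lies in $[x,f]$. So for every $c$ we have $c+\tau\le p^-(x)$ or $p^+(x)\le c+2\tau$. Hence both coordinates are finite, and $p^+(x)\le p^-(x)+\tau+1$. This proves (a).

By (a), there cannot be two runs along $\ell$ in the same direction. Suppose a negative run is followed by a positive one; the other case is symmetric. Take $[e,f]$ containing a long positive segment of $\ell$, and redirect the path to $f$ at the positive run. Then $[f,x]$ and $[f,e]$ traverse the first run in opposite directions, contrary to Lemma \ref{basic}. The rest of (b) follows from (a) and (A).
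\end{proof}

The next lemma, like several later ones, will also be used with all paths reversed.

\begin{lemma}\label{reversal}
Suppose that $[x,y]$ and $[x,y']$ both have runs along $\ell$. Then the subpaths preceding these runs coincide except for small terminal segments. Consequently, an earlier run of measure at least $3t$ in one path has a counterpart in the other, along the same line and with the same beginning, and their ends are fewer than $t+2\tau$ periods apart.
\end{lemma}

\begin{proof}
Let $a$ and $a'$ be the preceding subpaths. If the runs have the same direction, then $a=a'$. Otherwise, by Lemma \ref{projection}, we may assume that $y=f$ and $y'=e$, where $[e,f]$ contains a segment of $\ell$ extending far to both sides of $p^\pm(x)$.

Apply (B) to $[x,e]$ and $[e,f]$ to get $[x,f]=X_0\delta Y_0$. The run in $[x,f]$ is maximal, so $Y_0$ contains no edge of $a$. The part of $X_0$ beyond $a'$ is marker-free, since otherwise $[f,x]$ and $[f,e]$ would traverse a marker on $\ell$ in opposite directions. Hence the part of $a$ beyond its common prefix with $a'$ is small, and symmetrically for $a'$.

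An earlier run shares fewer than $t$ of its periods with the run along $\ell$, and fewer than $2\tau$ with the small segment. This gives the last statement.
\end{proof}

Put $\pi_\ell(y)=\lfloor p^+(y)\rfloor$. Let $A(\ell,y)$ be the positive ray of $y$, read backwards. It comes from $+\infty$ along $\ell$, leaves $\ell$ at $p^+(y)$, and ends at $y$. Finitely many paths $A(\ell,y)$ with the same $\ell$ can be treated as canonical paths with a common remote starting point.

Suppose that $A(\ell,y)$ has a later run of measure at least $10t$ along a line $\lambda$. Call the subpath between the two runs the \emph{gap}; it is empty if they overlap. By Lemmas \ref{projection} and \ref{reversal}, for all $y^+$ with $\pi_\lambda(y^+)$ large enough, the paths $A(\ell,y^+)$ have positive runs along $\lambda$ and coincide up to these runs. Denote the common value of $\pi_\ell(y^+)$ by $\pi_\ell(\lambda)$. Lemma \ref{reversal} gives
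\begin{equation}\label{gap}
|\pi_\ell(\lambda)-\pi_\ell(y)|\le2t,\qquad\text{and}\qquad \pi_\ell(\lambda)=\pi_\ell(y)\ \text{ if the gap is not small.}
\end{equation}

\subsection{Angles}

The number $\pi_\ell(y)$ may depend on the direction in which $\lambda$ is traversed, whereas $\pi_\ell(\lambda)$ does not. We use the latter whenever the run along $\lambda$ is long enough.

Let $K_0,K_1,\ldots$ be the Thue--Morse sequence with values $20t$ and $40t$. It is cube-free. We define integers $\varphi^j_\ell(y)$ for $j\ge0$. Consider the first run of measure at least $10t$ in $A(\ell,y)$ after the initial one. If it exists, suppose it goes along $\lambda$ and begins at the coordinate $s$. Put
\begin{equation}\label{phi}
\varphi^j_\ell(y)=
\begin{cases}
\pi_\ell(\lambda)&\text{if this run exists and } |\varphi^{j+1}_\lambda(y)-s|\ge K_j,\\
\pi_\ell(y)&\text{otherwise.}
\end{cases}
\end{equation}
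The recursion terminates, because by Lemma \ref{reversal} the lines it visits have later and later runs in $A(\ell,y)$. By (\ref{gap}), $|\varphi^j_\ell-\pi_\ell|\le2t$. So the quantity compared with $K_j$ in (\ref{phi}) is within $3t$ of the measure of the run. We write $\varphi_\ell=\varphi^0_\ell$.

\begin{lemma}\label{shield}
Let canonical paths $\gamma$ and $\gamma'$ end at $y$ and $y'$ and have runs along $\ell$. Suppose that after these runs they contain either

\noindent{\bf (a)} runs of measure at least $50t$ along the same line $\lambda$, or

\noindent{\bf (b)} the same subpath labelled $U^{40}$.

\noindent Then $\varphi_\ell(y)=\varphi_\ell(y')$.
\end{lemma}

\begin{proof}
(a) We prove $\varphi^j_\ell(y)=\varphi^j_\ell(y')$ for all $j$, by induction on the number of runs of $\gamma$ between $\ell$ and $\lambda$. The paths $A=A(\ell,y)$ and $A'=A(\ell,y')$ have runs of measure at least $48t$ along $\lambda$. They coincide up to small segments preceding these runs. Let $R$ and $R'$ be the runs used in (\ref{phi}).

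If both go along $\lambda$, then both values are $\pi_\ell(\lambda)$. If both go along the same other line, then they have the same beginning and $\pi_\ell(y)=\pi_\ell(y')$. That line has runs between $\ell$ and $\lambda$ in both $\gamma$ and $\gamma'$, so the inductive assumption applies.

In the remaining case we may assume that $R$ does not go along $\lambda$ and that its counterpart in $A'$ precedes $R'$. This counterpart has measure between $8t$ and $10t$. So the gap in $A'$ is not small, and $\varphi^j_\ell(y')=\pi_\ell(y')$. Also $\|R\|<12t$, so $\varphi^j_\ell(y)=\pi_\ell(y)$. These values are equal, since $A$ and $A'$ coincide beyond their initial runs.

(b) Replace $\gamma$ and $\gamma'$ by $A(\ell,y)$ and $A(\ell,y')$. They contain the last 36 periods of the given subpath, which form a path $\Pi$, and they coincide up to the end of $\Pi$. Suppose the conclusion fails. Starting with $\ell_0=\ell$, we find lines $\ell_j$ with runs $R_j$ in $\gamma$ such that $\varphi^j_{\ell_j}(y)\ne\varphi^j_{\ell_j}(y')$.

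Assume that $R_j$ ends at least 20 periods of $U$ before the end of $\Pi$. Then $A(\ell_j,y)$ and $A(\ell_j,y')$ contain the last 16 periods of $\Pi$, and they coincide up to its end. In at least one of them, the run used in (\ref{phi}) begins before the last 6 periods. Otherwise (\ref{gap}) would make both values equal to $\pi_{\ell_j}(y)=\pi_{\ell_j}(y')$. This run ends before the end of $\Pi$, so it is the same in both paths. Let $\ell_{j+1}$ be its line and $R_{j+1}$ its counterpart in $\gamma$.

The two values differ, so the inequality in (\ref{phi}) holds for exactly one of $y,y'$. Therefore
\[
\varphi^{j+1}_{\ell_{j+1}}(y)\ne\varphi^{j+1}_{\ell_{j+1}}(y')\qquad\text{and}\qquad \bigl|\,\|R_{j+1}\|-K_j\bigr|\le5t .
\]
The gap must also be small. Hence $\gamma$ has no run of measure at least $5t$ between $R_j$ and $R_{j+1}$.

We continue until some $R_j$ ends within the last 20 periods. This run lies strictly inside $\Pi$. Thus $\Pi$ has runs of measure at least $5t$, and they recur, with the same measures, in every period. Those ending in periods 5 through 16 of $\Pi$ are consecutive terms of $R_1,R_2,\ldots$. Since $\|R_{j+1}\|$ determines $K_j$, the sequence $(K_j)$ contains a cube. This is a contradiction.
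\end{proof}

The \emph{angle} of a pair of vertices $(x,y)$ at a line $\ell$ is the integer
\[
\theta_\ell(x,y)=\varphi_\ell(y)-\varphi_\ell(x).
\]
Angles are invariant under the action of $G_k$, and $\theta_\ell(x,y)=\theta_\ell(x,z)+\theta_\ell(z,y)$. By Lemma \ref{projection}, $\theta_\ell(x,y)$ is within $5t$ of the signed measure of the run of $[x,y]$ along $\ell$, taken to be 0 if there is no such run.

Call $\ell$ \emph{long} for $(x,y)$ if $|\theta_\ell(x,y)|\ge60t$. Long lines are ordered by the positions of their runs in $[x,y]$.

\begin{lemma}\label{long}
{\bf (a)} If $\ell$ is long for both $(x,y)$ and $(x,y')$, then the long lines preceding $\ell$, their order, and their angles are the same for the two pairs.

\noindent{\bf (b)} As $z$ ranges over the base points of $\ell$, the angle $\theta_\ell(x,z)$ takes every integer value. If $\ell$ is long for $(x,z)$, then the part of $[x,z]$ after the run along $\ell$ is marker-free.

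\noindent{\bf (c)} For any $x,y,z$, all but at most six long lines $\ell$ of $(x,y)$ satisfy $\theta_\ell(x,y)=\theta_\ell(x,z)$ or $\theta_\ell(x,y)=\theta_\ell(z,y)$.
\end{lemma}

\begin{proof}
Part (a) follows from Lemmas \ref{reversal} and \ref{shield}(a).

In (b), invariance gives $\varphi_\ell(\ell(i+1))=\varphi_\ell(\ell(i))+1$. By Lemma \ref{projection}, the part after the run depends only on $z$ and on the direction of the run. So we may take $x$ on $\ell$ far from $z$, and then (C) applies.

For (c), write $[x,y]=X_0\delta Y_0$ as in (B). Among the long runs contained in $X_0$, all but the last satisfy $\varphi_\ell(y)=\varphi_\ell(z)$ by Lemma \ref{shield}(a). The same argument applies to $Y_0$. Any other long run contains an endpoint of $\delta$, and each endpoint lies in at most two long runs.
\end{proof}

Define the \emph{height} of a pair by $H(x,y)=\sum_\ell\max(0,|\theta_\ell(x,y)|-60t)$. Part (c) gives
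\begin{equation}\label{height}
H(x,y)\le H(x,z)+H(z,y)+360t .
\end{equation}

\subsection{Turns and the choice of representatives}

For a line $\ell$ with period $u$, the element $\rho_\ell=\ell(0)u^d\ell(0)^{-1}$ shifts $\ell$ by $d$ periods. Let $N$ be the subgroup generated by all $\rho_\ell$. It is normal, and we put $G_{k+1}=G_k/N$.

Suppose $[x,y]$ has a run $R$ of measure at least $0.4d$ along $\ell$. The \emph{turn} at $\ell$ replaces $y$ by $\rho y$, where $\rho=\rho_\ell^{\pm1}$ shifts against the direction of $R$. In terms of words, it replaces a subword $v^l$ of $R$, where $v=u^{\pm1}$, by $v^{l-d}$. Turning several lines simultaneously replaces $y$ by $\rho_1\cdots\rho_sy$, with the factors in the order of the runs.

A turn is \emph{mild} if $\ell$ is long for $(x,\rho y)$, and \emph{collapsing} otherwise. Apply Lemmas \ref{reversal} and \ref{long}(a) on both sides of $\ell$. They show that a mild turn has two properties:
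\begin{itemize}
\item it preserves all other long lines and their angles, the later lines being translated by $\rho$;
\item in the canonical word, it replaces $R$ and two adjacent small words by a run and two small words.
\end{itemize}

Call $\ell$ \emph{excessive} for $(x,y)$ if $|\theta_\ell(x,y)|>d/2$. Call the pair $(x,y)$ \emph{reduced} if it has no excessive lines.

\begin{lemma}\label{decrease}
Turning $s$ excessive lines simultaneously decreases the height by at least $s$.
\end{lemma}

\begin{proof}
Perform the mild turns first. Each of them decreases $H$ by at least 1. Let $\ell_1,\ldots,\ell_r$ be the remaining lines and $\rho_1,\ldots,\rho_r$ the corresponding shifts. Their angles have absolute values within $60t$ of $d$, so each $\ell_i$ contributes at least $880t$ to $H$.

Choose a base point $z_i$ of $\ell_i$ with $\theta_{\ell_i}(x,z_i)=\pm120t$, the sign being that of $\theta_{\ell_i}(x,y)$. Put $z_i'=\rho_i^{-1}z_i$. Then $60t<|\theta_{\ell_i}(z_i',y)|<180t$. Suitable translates of the pairs
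\[
(x,z_1),\ (z_1',z_2),\ \ldots,\ (z_r',y)
\]
form a chain from $x$ to $\rho_1\cdots\rho_ry$. By Lemma \ref{long}(a),(b), each $\ell_i$ is long for two of these pairs and contributes at most $180t$ in total. Every other long line of $(x,y)$ is long for exactly one of them, with its old angle, and there are no further long lines. By (\ref{height}), the height drops by at least $(880-180-360)tr$.
\end{proof}

\begin{lemma}\label{unique}
For every $x$, each coset $Ny$ contains exactly one vertex $y^*$ such that $(x,y^*)$ is reduced.
\end{lemma}

\begin{proof}
Call a turn at an excessive line a reduction. The angles $\theta_\ell(x,y)$ and $\theta_\ell(x,\rho_\ell y)$ are integers that differ by $d$. Since $d$ is odd, at least one of them exceeds $d/2$ in absolute value, and one of the vertices $y,\rho_\ell y$ is a reduction of the other. So it suffices to show that all maximal sequences of reductions from a vertex $y$ end at the same vertex.

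We use induction on $H(x,y)$. Let $y_1$ and $y_2$ be reductions of $y$ at different lines, and let $y_{12}$ be obtained by turning both lines. By Lemma \ref{decrease}, the inductive assumption applies to all three vertices. Each $y_i$ differs from $y_{12}$ by some $\rho_\ell^{\pm1}$, so one of the two is a reduction of the other. Hence all three lead to the same vertex.
\end{proof}

We define $\mathcal C_{k+1}$ to be the set of labels of the paths $[x,y]$ with $(x,y)$ reduced. It is closed under inversion and contains the empty word. By Lemma \ref{unique}, it is a set of representatives for $G_{k+1}$.

\subsection{Products and subwords}

The bounds on the number of turns in the next two lemmas are the basis of our algorithms.

\begin{lemma}\label{product}
Let $(x,z)$ and $(z,y)$ be reduced. Turn excessive lines of $(x,y)$ one at a time, beginning with a collapsing turn if there is one. Then the pair is reduced after at most seven turns. Moreover, {\rm (B)} holds for $\mathcal C_{k+1}$.
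\end{lemma}

\begin{proof}
By Lemma \ref{long}(c), there are at most six excessive lines. Suppose first that all their turns are mild. Then these turns make the pair reduced.

Write $[x,y]=X_0\delta Y_0$ as in (B). The part of $X_0$ after an excessive run is thin, since otherwise Lemma \ref{shield}(b) would give $\theta_\ell(x,y)=\theta_\ell(x,z)$. The same holds for the part of $Y_0$ before an excessive run. So, after shortening $X_0$ and $Y_0$, all excessive runs lie in a middle part that is a product of five thin words. Each turn adds at most four thin factors to the middle part. At the end there are at most 29.

Now suppose that the turn at $\ell$ is collapsing and takes $y$ to $y'$. As $|\theta_\ell(x,y)|<d$, we have $\theta_\ell(x,y')\ne0$. As $|\theta_\ell(x,y)|>d-60t$, the line $\ell$ is long for both $(x,z)$ and $(z,y)$.

Choose $z_1$ on $\ell$ as in the proof of Lemma \ref{decrease}. By Lemma \ref{long}(a),(b), the pairs $(x,z_1)$ and $(z_1,y')$ are reduced. By Lemma \ref{reversal}, the label of $[x,z_1]$ is a prefix of the label of $[x,z]$ followed by three thin words. The symmetric statement holds for $[z_1,y']$ and $[z,y]$.

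We claim that $(x,y')$ has no collapsing turn. The line of such a turn would be different from $\ell$, and it would be long for both $(z_1,x)$ and $(z_1,y')$. It would follow $\ell$ in both pairs. Then Lemma \ref{long}(a) would give $\theta_\ell(x,y')=0$, a contradiction.

So the first case applies to $x,z_1,y'$. The final middle part has at most 35 thin factors, and it contains no $(k+1)$-marker.
\end{proof}

\begin{lemma}\label{subword}
Let $\gamma$ be a subpath of $[x,y]$ from $p$ to $q$ that meets no excessive run. Then $(p,q)$ has at most two excessive lines, and their angles are at most $d/2+11t$ in absolute value. After these lines are turned, the images in $G_{k+1}$ of $\gamma$ and of the resulting path satisfy {\rm (C)} with $(k+1)$-markers.
\end{lemma}

\begin{proof}
Let $\alpha$ be the common part of $\gamma$ and $[p,q]$ given by (C). Let $\ell$ be excessive for $(p,q)$. All but $2\tau$ periods of its run lie in $\alpha$, and $\ell$ is not excessive for $(x,y)$. This gives the bound on the angle, so the turn at $\ell$ is mild.

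We also get $\varphi_\ell(q)\ne\varphi_\ell(y)$ or $\varphi_\ell(p)\ne\varphi_\ell(x)$. In the first case Lemma \ref{shield} shows that $\ell$ is the last long line of $(p,q)$ and that the part of $\alpha$ after its run is thin. The second case is symmetric. So there are at most two turns. They affect only an initial and a terminal segment, each a product of at most ten thin words both before and after the turns.
\end{proof}

\noindent{\bf Proof of Theorem \ref{forms}.} It remains to check (A) and (D) for $k+1$.

For (A), let $aMb,\ a'Mb'\in\mathcal C_{k+1}$ with $M=U^\tau$. Realize these words as paths $[x,y]$ and $[x',y']$ through the same path labelled $M$. Then $[x,y']$ has label $aMb'$. Each of its runs is either followed or preceded by 40 periods of $M$. By Lemma \ref{shield}(b), its angle equals that for $(x,y)$ or that for $(x',y')$. So $(x,y')$ is reduced.

For (D), put $h(g)=\lim_{i\to\infty} H(x,g^iy)/i$ for $g\in G_k$. By (\ref{height}), this limit exists and does not depend on $x,y$. Take an element of $G_{k+1}$ with nontrivial $d$th power. Choose a preimage $g$ whose value of $h$ exceeds the infimum over all preimages by less than 1.

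By (D), $g=g_0^e$, where $e\ge1$ and $g_0$ is conjugate to an admissible period $U$. The rank of $U$ must be greater than $k+1$. So $g_0$ shifts a bi-infinite $U$-periodic path $\Lambda$ by one period. There are $x,y$ such that $[x,g_0^iy]$ contains $i$ periods of $\Lambda$ for every $i$. By Lemma \ref{shield}(b), a run of $\Lambda$ has the same angle in all canonical paths that contain it together with 40 periods on each side.

Suppose one of these angles is excessive. For a constant $c$, we can turn $i-c$ consecutive translates of this run in $[x,g_0^iy]$. This replaces $g_0^iy$ by $(\rho g_0)^{i-c}g_0^cy$, where $\rho\in N$ is fixed. By Lemma \ref{decrease}, $h(\rho g_0)\le h(g_0)-1$. Then the preimage $(\rho g_0)^e$ contradicts the choice of $g$.

So none of these angles is excessive. Lemma \ref{subword}, applied to a long segment of $\Lambda$, shows that $U$ is $(k+1)$-admissible. $\Box$

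\section{The length of canonical forms}\label{lengths}

Canonical words need not be geodesic. Here we show that they are not much longer than geodesics. Let $k(n)$ be the least $k$ with $(t/6)^k>4n$.

\begin{proposition}\label{limit}
The direct limit of the groups $G_k$ is the free Burnside group $B$ of exponent $d$. If $w$ has length at most $n$, then the word $\can_k(w)$ is the same for all $k\ge k(n)$. Denote it by $\can(w)$. If a subword $S$ of any word $\can(w')$ is equal in $B$ to a word of length $n$, then $|S|\le4^{k(n)}n$.
\end{proposition}

We first specify the standard periods, by induction on the rank. Take the lexicographically least cyclic shift $U$ of a period or its inverse. In rank 1 this is the standard period. In rank $i+1$, consider the runs of rank $i$ in $\cdots UUU\cdots$ that begin in a given copy of $U$, and take the first one of greatest measure. This measure is at least $t$. Shift $U$ so that it begins at the base point of this run nearest to its middle (the left one in case of a tie).

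Let $|g|_k$ and $\dist_k$ be the word length and the word metric in $G_k$, and put $\nu_k(g)=\lim|g^i|_k/i$.

\begin{lemma}\label{metric}
The following statements hold for every $k$.

\noindent{\bf (a)} Let $u$ be a $k$-admissible standard period of rank $k+1$. Then $\nu_k(u)\ge(t/6)^k$. If $[x,y]$ has a subpath labelled $u^{\pm2\tau}$ with midpoint $p$, then
\[
\dist_k(x,p)+\dist_k(p,y)\le\dist_k(x,y)+20\nu_k(u).
\]

\noindent{\bf (b)} We have $|S|_k\le2|S|_{k+1}$ for $S\in\mathcal C_{k+1}$, and $|S|_k\le4|S|_{k+1}$ for all subwords $S$ of such words.
\end{lemma}

\begin{proof}
Part (a) is clear for $k=0$. We assume (a) for $k$, and deduce (b) for $k$ and (a) for $k+1$.

By (a) and (C), $|u^i|_k+|u^j|_k\le|u^{i+j}|_k+20\nu_k(u)$ for $i,j\ge3\tau$. Hence $|u^i|_k\le(i+20)\nu_k(u)$ for $i\ge3\tau$. It follows that
\begin{equation}\label{powers}
i\,\nu_k(u)\le|u^i|_k\le(i+t)\nu_k(u)\qquad\text{for all } i\ge0 .
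\end{equation}

Let $R_1,\ldots,R_s$ be some runs of rank $k+1$ in $[x,y]$, in order, and let $\nu_i$ be the values of $\nu_k$ on their periods. Choose base points $p_i,q_i$ on $R_i$ that are $l_i\ge3\tau$ periods apart. Suppose the segments from $3\tau$ periods before $p_i$ to $3\tau$ periods after $q_i$ lie in their runs and are pairwise disjoint. Put $q_0=x$ and $p_{s+1}=y$. By (C), the canonical path from any chosen point to $y$ contains $\tau$ periods on each side of the next chosen point. So we can apply (a) at these points in succession and get
\begin{equation}\label{sum0}
\sum_{i=0}^s\dist_k(q_i,p_{i+1})+\sum_{i=1}^s(l_i-40)\nu_i\le\dist_k(x,y).
\end{equation}
If all $\|R_i\|\ge8t$, we take $p_i$ and $q_i$ between $2t$ and $2t+1$ periods from the ends of $R_i$. Then
\begin{equation}\label{sum}
\sum_{i=0}^s\dist_k(q_i,p_{i+1})+\sum_{i=1}^s(\|R_i\|-5t)\nu_i\le\dist_k(x,y).
\end{equation}

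Suppose these runs are turned. By (\ref{powers}), the new distance is at most the left side of (\ref{sum}) with $\|R_i\|-5t$ replaced by $\bigl|\|R_i\|-d\bigr|+6t$. Therefore turning any set of runs of measure at least $0.4d$ at most doubles the distance, and turning a run of measure at least $0.51d$ decreases it.

Let $(x,y^*)$ be reduced, and let $y$ be a vertex of $Ny^*$ nearest to $x$. All runs of rank $k+1$ in $[x,y]$ have measure less than $0.51d$. So $y^*$ is obtained from $y$ by simultaneous mild turns, which proves the first inequality in (b). Conversely, $y$ is obtained from $y^*$ by mild turns at runs of measure at least $0.48d$. The turns in Lemma \ref{subword} can be undone in the same way, and this proves the second inequality.

Next let $U$ be $k$-admissible of rank greater than $k+1$. Let $R$ be a run of rank $k+1$ in $\cdots UUU\cdots$ of greatest measure $\mu\ge t$, and let $v$ be its standard period. The copies of $R$ in every second period of $U$ are disjoint. Applying (\ref{sum0}) to them gives
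\begin{equation}\label{growth}
\nu_k(U)\ge\tfrac12(\mu-6\tau-42)\nu_k(v)\ge\mu\,\nu_k(v)/3 .
\end{equation}
If $U$ is $(k+1)$-admissible, then (b) gives $\nu_{k+1}(U)\ge\mu\,\nu_k(v)/6\ge(t/6)^{k+1}$.

Finally, let $U$ also be standard of rank $k+2$, and let $[x,y^*]$ contain $U^{\pm2\tau}$ with midpoint $p$. Then $p$ is a base point in the middle of a run $R$ as above. Consider the turns leading from $y^*$ to the nearest vertex $y$.

If $R$ is not turned, then the subword $v^{\pm2\tau}$ centered at $p$ survives. Indeed, if $\mu\ge0.48d$, then $R$ loses at most $2t$ periods at each end. If $\mu<0.48d$, then no turned run comes within ten periods of $U$ from $p$. So (a) applies at a point of $[x,y]$ that has the same image in $G_{k+1}$ as $p$.

If $R$ is turned, then $\mu\ge0.48d$, and (a) applies at a base point in the middle of the new run. The image of this point is within $(d/2+t)\nu_k(v)$ of the image of $p$.

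In both cases the error term in $G_{k+1}$ is at most $3\mu\,\nu_k(v)\le18\nu_{k+1}(U)$.
\end{proof}

Iterating part (b), we get
\begin{equation}\label{literal}
|S|\le4^k|S|_k\qquad\text{for every subword $S$ of a word from }\mathcal C_k .
\end{equation}

\noindent{\bf Proof of Proposition \ref{limit}.} By Lemma \ref{metric}(a) and (\ref{growth}), every $k$-admissible period has $\nu_k\ge(t/6)^k$. If $|w|\le n$ and $k\ge k(n)$, then (D) forces $w^d=1$ in $G_k$. Only $d$th powers have been imposed as relators, so the limit is $B$.

Let $k\ge k(n)$ and $|g|_k\le4n$. By (\ref{sum}), the pair $(1,g)$ has no long lines, so it is reduced. In particular, $\can_{k+1}(w)=\can_k(w)$.

Now let $S=w$ in $B$, with $|w|=n$. If $S=w$ in $G_{k+1}$ and $k\ge k(n)$, then $|S|_k\le4n$. So $(1,S)$ and $(1,w)$ are both reduced, and $S=w$ in $G_k$ by Lemma \ref{unique}. Hence $S=w$ in $G_{k(n)}$, and (\ref{literal}) applies. $\Box$

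\medskip
Reduced words without $t$th powers belong to every $\mathcal C_k$, so they are pairwise distinct in $B$. In particular, $B(m,d)$ is infinite for $m\ge2$.

\section{The worst-case complexity of the word problem}\label{worst}

\begin{theorem}\label{main}
There is an absolute constant $c$ such that, for every odd $d>10^8$ and every $m$, the word $\can(w)$ can be computed from a word $w$ of length $n$ in time $O(n^{1+c/\log d})$. In particular, the word problem in $B(m,d)$ is solvable within this time.
\end{theorem}

We use two recursive procedures. The procedure $\Cut_k$ takes a subword $S$ of a word from $\mathcal C_k$ and returns $\can_k(S)$. The procedure $\Mul_k$ takes $X,Y\in\mathcal C_k$ and returns $\can_k(XY)$. For $k=0$, the first does nothing and the second performs free cancellation.

Each procedure of level $k+1$ first calls the procedure of the same name at level $k$. Then it repeats the following steps on the current word $W\in\mathcal C_k$.
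\medskip

\noindent{\bf 1.} Compute the angles of all runs of rank $k+1$ and measure at least $0.4d$. If none is excessive, return $W$.
\medskip

\noindent{\bf 2.} Choose an excessive run, with a collapsing turn if possible. Write $W=au^lb$, cutting at the two base points of this run used in (\ref{sum}).
\medskip

\noindent{\bf 3.} Replace $W$ by $\can_k(au^{l-d}b)$. This takes three calls of $\Cut_k$ and two calls of $\Mul_k$.
\medskip

By Lemmas \ref{product} and \ref{subword}, Step 3 is performed at most seven times.

The \emph{weight} of a call of level $k$ is $|S|_k$ or $|X|_k+|Y|_k$, respectively. Weights are used only in the analysis. We say that a running time is \emph{quasilinear} in $L$ if it is $L\log^{O(1)}L$.

\begin{lemma}\label{angles}
Step 1 can be performed using $O(|W|_k)$ calls of level $k$ of total weight $O(|W|_k)$, with absolute implied constants. The remaining work is quasilinear in the total length of the words involved.
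\end{lemma}

\begin{proof}
All runs in a word of length $L$ can be found in quasilinear time. For each power of two $P$, compute the least periods of the subwords of length $4P$ that begin at multiples of $P$. This takes linear time on a Turing machine \cite{FP}. A run with period length in $(P/2,P]$ appears as a chain of such subwords, and its ends are then found letter by letter. Each letter lies in $O(\log L)$ runs. So ranks and standard periods can be read off this list in quasilinear time, in order of increasing period length.

Let $W$ label $[x,y]$. Let $R_1,\ldots,R_s$ be all its runs of rank $k+1$ and measure at least $8t$, with lines $\ell_i$ and standard periods $u_i$. Choose $p_i,q_i$ as in (\ref{sum}), and let $S_i$ be the subword from $q_i$ to $p_{i+1}$. Compute the words
\[
\can_k\bigl(u_i^{-20t}S_iu_{i+1}^{\pm20t}\bigr)\quad(1\le i<s),\qquad \can_k\bigl(u_s^{-20t}S_s\bigr).
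\]

Consider the two canonical paths that come from $+\infty$ along $\ell_i$ and go on to $\pm\infty$ along $\ell_{i+1}$. By Lemmas \ref{projection} and \ref{reversal}, they leave $\ell_i$ within $5t$ periods of $q_i$ and join $\ell_{i+1}$ within $5t$ periods of $p_{i+1}$. By (C), the computed words reproduce their subpaths from $q_iu_i^{20t}$ to $p_{i+1}u_{i+1}^{\pm20t}$, up to marker-free ends. The last word does the same for $A(\ell_s,y)$.

The marker-free ends leave $O(\tau)$ possibilities for the coordinate of a base point near an end of such a word. We find the right one by comparing the corresponding prefix or suffix with $O(\tau)$ powers of the period, using calls of level $k$. So we obtain $\pi_{\ell_i}(y)$, the beginning of the counterpart of $R_{i+1}$ in $A(\ell_i,y)$, and $\pi_{\ell_i}(\ell_{i+1})$ when it is defined.

If this counterpart has measure less than $10t$, then the gap before any later run is not small, and $\varphi^j_{\ell_i}(y)=\pi_{\ell_i}(y)$. Otherwise (\ref{phi}) expresses $\varphi^j_{\ell_i}(y)$ through the data just computed and $\varphi^{j+1}_{\ell_{i+1}}(y)$. The recursion need not go past a run of measure at least $50t$, since there the inequality in (\ref{phi}) always holds. So the evaluations needed in Step 1 visit each run a bounded number of times. The values $\varphi_{\ell_i}(x)$ are computed in the same way from $W^{-1}$.

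There are $O(s)$ calls. By (\ref{powers}), their total weight is $O\bigl(\sum|S_i|_k+t\sum\nu_k(u_i)\bigr)$. By (\ref{sum}), both quantities are $O(|W|_k)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.} Consider a call of level $k+1$ and weight $n$. By Lemma \ref{metric}(b), its first subcall has weight at most $4n$. In Step 3, (\ref{powers}) and (\ref{sum}) give
\[
|a|_k+|u^{l-d}|_k+|b|_k\le2|W|_k .
\]
Since there are at most seven turns, Lemma \ref{angles} gives an absolute constant $C\ge4$ such that the call makes at most $Cn$ calls of level $k$, of total weight at most $Cn$. By (\ref{literal}), its own work is quasilinear in $4^kCn$. Arguments and results of subcalls are kept on stacks, so a fixed number of tapes suffices. Summing over the levels, we see that a call of level $k$ and weight $n$ takes time quasilinear in $C^kn$.

Now let $|w|=n$ and $k=k(n)$. Letters are canonical words. Multiply them in pairs by $\Mul_k$, then multiply the results in pairs, and so on. There are $\lceil\log_2n\rceil$ rounds, each of total weight at most $n$. The output is $\can_k(w)=\can(w)$. Since $C^k=O(n^{\log C/\log(t/6)})$, the theorem follows. $\Box$

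\medskip
We will need one more consequence of the procedures. A \emph{move} on a word is one of two operations: deleting a subword $ss^{-1}$, or deleting a subword $u^l$ with $l\ge3$ and inserting $u^{l-d}$ in its place.

\begin{lemma}\label{moves}
If $|w|+|w'|\le n$, then the word $\can(w)\can(w')$ can be transformed into $\can(ww')$ by at most $50^{k(n)}$ moves.
\end{lemma}

\begin{proof}
Step 1 does not change the current word. So each procedure of level $k$ transforms its input into its output by at most $c_k$ moves, where $c_0=1$ and $c_{k+1}=c_k+7(1+5c_k)\le50c_k$.
\end{proof}

\section{The average-case complexity of the word problem}\label{average}

\begin{theorem}\label{linear}
There is $d_0$ such that, for every odd $d\ge d_0$ and every $m$, the average-case time complexity of the word problem in $B=B(m,d)$ is linear.
\end{theorem}

We may assume $m\ge2$. We describe a linear-time test that is passed by almost all words and by no trivial word. The test looks for coincidences among a sparse family of short subwords. Lemma \ref{moves} will show that a word with few coincidences cannot be erased. The hierarchy of good and bad blocks below is a familiar device, cf.\ \cite{Gacs}.

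First we need a bound that is uniform in $m$ and $d$. There are absolute constants $C_1,c_1>0$ such that, for a random $w\in W_n$,
\begin{equation}\label{return}
\Pr(w=1\text{ in }B)\le C_1\exp(-c_1n^{1/3}).
\end{equation}
Indeed, map $B$ onto $B(2,d)$ by sending $\lfloor m/2\rfloor$ generators to the first generator and the others to the second. This gives a symmetric random walk in which each of the four letters has probability at least $1/6$. There are exponentially many positive cube-free words in two letters \cite{Brandenburg}, and they are distinct in $B(2,d)$. For a group of exponential growth, (\ref{return}) is a theorem of Varopoulos, see \cite[Section 14]{Woess}. Its proof through the isoperimetric inequality gives constants that depend only on the lower bounds for the growth and for the step probabilities.

\subsection{The test}

Let $E$ be a large absolute constant, and let $w$ have length $n>2^{1000E}$. Put $e_J=\lceil(\log_2n)/1000\rceil$ and $e_{j-1}=\lceil e_j/20000\rceil$. Stop at the first term that is at most $E$, and number the terms so that it is $e_0$. Put $z_j=2^{e_j}$ and $b_j=z_j^{1000}$. Then
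\[
z_J\le n\le b_J,\qquad b_j^{15}\le z_{j+1},\qquad b_{j+1}\le b_j^{20000}.
\]
By choosing $E$ we make all $z_j$ as large as the estimates below require.

Then we choose $d_0$ so large that $t>b_0$, that $\can$ is computable in quadratic time, and that $50^{k(L)}\le100L^{\varepsilon}$ for all $L\ge1$, where $\varepsilon=10^{-7}$.

Number the letters of $w$ from 0. A \emph{dyadic block} is the part of $w$ in positions $[i2^v,(i+1)2^v)$. If $2^v=b_j$, we call it a \emph{$j$-block}. The last block of each size may be incomplete, and $w$ itself is a $J$-block.

Let $i\ge1$, and let $2^v$ be the largest power of two dividing $i$. The \emph{window} at $i$ is the subword of length $2^{\lfloor0.6v\rfloor}$ beginning at position $i$, cut off at the end of $w$. Take the windows at positions divisible by $z_j^{30}$, and keep at most the first $z_j^{36}$ letters of each. The subwords of these pieces whose length is between $z_j$ and $z_j^3$ are the \emph{$j$-samples}.

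A 0-block is \emph{good} if it has no freely trivial subword of length at least $z_0$. A $(j+1)$-block is \emph{good} if both of the following conditions hold:
\begin{itemize}
\item[(i)] at most $b_j$ of its $j$-blocks are bad or incomplete;
\item[(ii)] no two disjoint $j$-samples in it are equal or mutually inverse in $B$.
\end{itemize}
The test is whether $w$ is a good $J$-block.

\begin{lemma}\label{test}
The test takes time $O(n)$. A random word fails it with probability at most $1/n$.
\end{lemma}

\begin{proof}
In one pass with a binary counter, copy all windows, tagged with their numbers $v$, to another tape. This takes time $O\bigl(\sum_vn2^{-v}(2^{0.6v}+v)\bigr)=O(n)$. The list of windows needed at level $j$ is obtained from the previous list by discarding entries. It has size $O(nz_j^{-12})$.

There are $O(nz_j^{-9})$ samples at level $j$, and computing the canonical form of one takes time $O(z_j^6)$. Condition (ii) is checked by sorting these forms and their inverses separately in each $(j+1)$-block, with positions stored modulo $b_{j+1}$. Condition (i) is checked from the list of results of the previous level. So level $j$ costs $O(n/z_j)$, and the total is $O(n)$. The 0-blocks have bounded length and cost $O(n)$ altogether.

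Let $P_j$ be the largest probability that a $j$-block is bad. Disjoint subwords of $w$ are independent. So (\ref{return}) gives $P_0\le C_1b_0^2\exp(-c_1z_0^{1/3})$ and
\[
P_{j+1}\le(b_{j+1}P_j)^{b_j}+2C_1b_{j+1}^4\exp(-c_1z_j^{1/3}).
\]
By induction, $P_j\le b_j^{-30000}$.
\end{proof}

\subsection{Good words are nontrivial}

Call a subword $\sigma$ of a word $Z$ \emph{unique} if $\sigma$ occurs in $Z$ exactly once and $\sigma^{-1}$ does not occur.

\begin{lemma}\label{erase}
Suppose that a sequence of $s$ moves applied to $Z$ deletes every letter of $Z$. Then $Z$ has at most $10rs$ unique subwords of length $r$.
\end{lemma}

\begin{proof}
For each move, exclude the following words of length $r$ together with their inverses: those crossing an end of the deleted subword before the move; those crossing an end of the (possibly empty) inserted subword after it; and the $u$-periodic ones, if the move deletes $u^l$ with $|u|\le r$. At most $10rs$ words are excluded.

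Let $\sigma$ be unique before a move and not excluded. It does not lie in a deleted word $ss^{-1}$, since then $\sigma^{-1}$ would occur. Neither $\sigma$ nor $\sigma^{-1}$ lies in a deleted word $u^l$ or in the inserted word $u^{l-d}$, since then one of them would occur twice in $u^l$. So the move does not touch $\sigma$ and leaves it unique. Hence $\sigma$ is never deleted, a contradiction.
\end{proof}

For each dyadic block $I$ fix a sequence of moves from $I$ to $\can(I)$: treat its two halves first, and then \emph{merge} them by Lemma \ref{moves}. Inside 0-blocks we use only free cancellation, which is possible since $b_0<t$. These moves serve only in the proof; the test does not perform them. A letter of $\can(I)$ is \emph{original} if it is a letter of $I$ that was never deleted, and \emph{new} otherwise. The subword of $\can(I)$ from one original letter to another is equal in $B$ to the corresponding subword of $I$.

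\begin{lemma}\label{survive}
Let $I$ be a good $j$-block. Then:

\noindent{\bf (a)} among any $z_j$ consecutive letters of $I$, at least one survives in $\can(I)$;

\noindent{\bf (b)} in any subword of $\can(I)$ of length at least $z_j$, the proportion of new letters is at most $\eta_j=\sum_{i<j}b_i^{-0.3}<1/4$.
\end{lemma}

\begin{proof}
For $j=0$ this follows from the definition. Assume it for $j$, and let $I$ be a good $(j+1)$-block. Write $z=z_j$, $b=b_j$, and $r=z^{100}=b^{0.1}$. Let $X_1,\ldots,X_q$ be the canonical forms of the $j$-blocks of $I$. By Proposition \ref{limit}, $|X_i|\le b^2$. Call $X_i$ \emph{regular} if its block is good and complete. A regular $X_i$ has at least $b^{0.9}$ original letters.
\medskip

\noindent{\bf 1.} We claim that no word of length $r$ has two occurrences in the regular words $X_i$, where occurrences of its inverse are counted too.

Suppose otherwise. A word cannot overlap its inverse inside a reduced word, and a word that overlaps itself is periodic. So in all cases the regular words contain disjoint subwords $Y$ and $Y'=Y^{\pm1}$ of length at least $r/4$.

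By (b), among any $z$ consecutive letters of $Y$ there is an original one whose partner in $Y'$ is also original. Let $(i_1,i_1'),(i_2,i_2'),\ldots$ be the positions in $w$ of all such pairs of letters. There are at least $z^{98}$ pairs. The two sequences of positions are strictly monotone and span disjoint intervals. By (a), their steps are at most $z^2$.

The first interval contains the first $z^{36}$ letters of a window at a multiple of $z^{60}$. These letters include at least $z^{34}$ consecutive terms $i_\alpha$. The corresponding terms $i_\alpha'$ span an interval that contains the first $z^{18}$ letters of a window at a multiple of $z^{30}$. Take $z$ consecutive terms $i'_\alpha$ among these letters. They span a $j$-sample, and so do their partners $i_\alpha$. The two samples are disjoint, and they are equal or mutually inverse in $B$. This contradicts (ii).
\medskip

\noindent{\bf 2.} Consider the moves that transform $Z=X_1\cdots X_q$ into $\can(I)$. A \emph{zone} is a maximal nonempty subword of $Z$ all of whose letters get deleted. Every move takes place within one zone. In the end the zone is replaced by a subword of $\can(I)$, its \emph{filling}, which is equal to it in $B$. By Proposition \ref{limit}, a zone of length $L$ has a filling of length at most $100L^2$.

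Any $h$ consecutive $j$-blocks meet at most $h+2\log_2b_{j+1}$ larger dyadic blocks of $I$. The merges of these dyadic blocks take at most $hb^{0.02}$ moves in total. A merge acts only in zones that contain letters coming from its own block. Therefore $h$ consecutive words $X_i$ meet at most $hb^{0.02}$ zones, and a zone contained in them is erased by at most $hb^{0.02}$ moves.

Let a zone $Z_0$ span $h$ consecutive words $X_i$ and have $\beta$ letters in irregular ones. At most $hr+\beta$ of its subwords of length $r$ do not lie inside a regular $X_i$. By part 1, each of these is equal or inverse to at most one of the remaining subwords. So $Z_0$ has at least $|Z_0|-r-2(hr+\beta)$ unique subwords of length $r$. Lemma \ref{erase} gives
\begin{equation}\label{zone}
|Z_0|\le2\beta+hb^{0.13}.
\end{equation}

If all $h$ words are regular, then $|Z_0|\ge(h-2)b^{0.9}$, and (\ref{zone}) forces $h\le2$. Such a zone has length at most $b^{0.2}$, and its filling has length at most $b^{0.5}$.

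By (i), there are at most $b^3$ other zones. For each of them $\beta\le b^3$ and $|Z_0|\ge(h-b-2)b^{0.9}$. So (\ref{zone}) gives $h\le b^3$ and $|Z_0|\le b^4$. These zones have at most $b^7$ letters in total, and their fillings have at most $b^{12}$.
\medskip

\noindent{\bf 3.} By part 2, any $h$ consecutive words $X_i$ lose at most $hb^{0.22}+b^7$ letters. If $h\ge b^7$, then at least $hb^{0.9}/2$ of their original letters survive. Since $z_{j+1}\ge b^{15}$, this proves (a).

For (b), let $Y$ be a subword of $\can(I)$ of length $L\ge b^{15}$. Suppose that the letters of $Z$ in $Y$ span $h$ consecutive words $X_i$. The previous paragraph gives $h\le3Lb^{-0.9}$. The word $Y$ meets $O(hb^{0.02})$ fillings, which contribute $O(hb^{0.52}+b^{12})$ new letters. The rest of $Y$ consists of $O(hb^{0.02})$ subwords of the words $X_i$. The irregular words contribute at most $b^3$ letters, and a subword of length $l$ of a regular word has at most $\eta_jl+z$ new letters. The total is at most
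\[
\eta_jL+O(Lb^{-0.38}+b^{12})\le\eta_{j+1}L .\qedhere
\]
\end{proof}

\noindent{\bf Proof of Theorem \ref{linear}.} Run the test. If $w$ passes, then $\can(w)$ is nonempty by Lemma \ref{survive}(a), because $n\ge z_J$. So $w\ne1$ in $B$. If $w$ fails, run the algorithm of Theorem \ref{main}. By Lemma \ref{test}, the expected runtime is $O(n)+\frac1n\cdot O(n^2)=O(n)$. $\Box$

\section{The identity problem}\label{identity}

The identity problem in $\mathcal B_d$ asks whether a given word in the variables $x_1,x_2,\ldots$ is a law in all groups of exponent $d$. The number of variables is not bounded. As in \cite[Section 6]{OS}, indices are written in binary, $n$ is the length of the code of the input, and averages are taken over all codes of length $n$.

\begin{theorem}
There is an absolute constant $c$ such that, for every odd $d>10^8$, the worst-case time complexity of the identity problem in $\mathcal B_d$ is $O(n^{1+c/\log d})$. Its average-case time complexity is linear.
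\end{theorem}

\begin{proof}
By sorting, rename the variables of the input as $x_1,\ldots,x_m$ with $m\le n$. The word is a law if and only if it is trivial in $B(m,d)$. No constant in Sections \ref{canonical} and \ref{lengths} depends on $m$, and the algorithm of Section \ref{worst} only copies, inverts and compares letters. So the unbounded alphabet costs a factor polynomial in $\log n$, which is absorbed by increasing $c$.

It is proved in \cite[Section 6]{OS} that if the identity problem in a variety has worst-case complexity $O(\exp(n^\theta))$ with $\theta<1/2$, then its average-case complexity is linear. This gives the second statement.
\end{proof}

\section{Open problems}

\begin{itemize}
\item[1.] Is the worst-case complexity of the word problem in $B(m,d)$ quasilinear for a fixed large odd $d$? Our estimates lose a constant factor in each rank, both in the number of calls and in the length of canonical words.
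\medskip
\item[2.] Can one compute the geodesic length of an element of $B(m,d)$ in polynomial time? Is the conjugacy problem solvable in almost linear time?
\medskip
\item[3.] Do Theorems \ref{main} and \ref{linear} hold for large even exponents? We used that $d$ is odd in Lemma \ref{unique}, to exclude angles equal to $d/2$.
\end{itemize}

\end{document}
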